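\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Nowhere $C^1$ minimizers]{Minimizers of strictly convex functionals that are nowhere $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $n \geq 4$, strict convexity of $F$ implies no partial $C^1$ regularity for scalar minimizers of $\int F(\nabla u)\,dx$. We construct a Lipschitz minimizer whose gradient fills the same three-dimensional ball in every open set, and a minimizer that is not Lipschitz in any open set. With an integrand that is also $C^1$, we obtain a singular set of nearly full measure. We then give a strictly convex norm on $\R^5$ and a minimizer of the associated perimeter that is nowhere a Lipschitz graph. The examples come from a construction in $\R^3$ for the Euler-Lagrange equation with a small bounded right side.
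\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the size of the singular set of scalar minimizers of
\begin{equation}\label{Functional}
E(u) = \int_{B_1} F(\nabla u)\,dx,
\end{equation}
where $B_1 \subset \R^n$ and $F$ is convex with at most quadratic growth. We call $u \in H^1(B_1)$ a minimizer if $E(u) \leq E(u+\varphi)$ for every $\varphi \in H^1_0(B_1)$. For $F \in C^1$ this is equivalent to
\begin{equation}\label{EL}
L_Fu := \dv(\nabla F(\nabla u)) = 0
\end{equation}
in the sense of distributions.

When $F$ is smooth and $D^2F > 0$, Lipschitz minimizers are smooth by the theorem of De Giorgi and Nash (\cite{DG}, \cite{Na}). When $F$ is affine on a segment, there are minimizers with nowhere continuous gradient. De Silva and Savin \cite{DS} asked whether strict convexity, which removes this obstruction, forces $C^1$ regularity. They proved that it does in the plane if $D^2F$ degenerates at finitely many points, and their work was extended in \cite{LL}, \cite{La} and \cite{LT}. Mooney \cite{M1} found a counterexample in $\R^4$, which is analytic away from a single point. This leaves the question of partial regularity:
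\begin{equation}\label{Question}
\text{\it If $F$ is strictly convex, is $\nabla u$ continuous almost everywhere?}
\end{equation}

There are good reasons to expect that it is. The gradient is continuous near each of its Lebesgue points whose value has a neighborhood in which $D^2F$ is continuous and positive (see \cite{AG}, \cite{S}, \cite{CF}). Moreover, Lamy and Tione \cite{LT} recently showed, for any continuous strictly monotone field in place of $\nabla F$, that the gradient of a Lipschitz solution has vanishing mean oscillation away from an $\mathcal{H}^{n-1}$-null set. For $n = 2$ they proved that it is continuous away from this set, which answers (\ref{Question}) in the plane when $F \in C^1$.

We show that the answer is negative in every dimension $n \geq 4$, and that there need not be a single point of continuity. We also show that partial Lipschitz regularity fails, both for (\ref{Functional}) and for anisotropic perimeters. In each case the integrand is strictly convex and is a small perturbation of the Dirichlet or area integrand.

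\begin{rem}
Nowhere $C^1$ solutions of elliptic \emph{systems} were constructed by M\"uller and \v{S}ver\'ak \cite{MS} using convex integration. Those maps are critical points and not minimizers. Our examples are scalar, and each is the unique minimizer for its boundary values. There is thus no flexibility for a fixed equation, and we have to build $F$ and $u$ together.
\end{rem}

\begin{rem}
By \cite{CF} and \cite{M1}, the sets $\nabla u(B_r(x))$ localize as $r \to 0$ either to a point or to the convex hull of the set where $D^2F$ degenerates. Our examples show that strict convexity gives no further localization in general, even for typical $x$. See \cite{M2} for a survey of this circle of ideas.
\end{rem}

Section \ref{Statements} contains the precise statements, along with a discussion of the case $n = 3$. The main construction, which takes place in $\R^3$, is carried out in Section \ref{Construction}. In Section \ref{Lifting} we add a variable to obtain minimizers, and in Section \ref{C1Section} we treat $C^1$ integrands. The Appendix contains the proof of a stability lemma that is used in Sections \ref{Construction} and \ref{C1Section}.

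\section{Statements of Results}\label{Statements}
For an open set $V$ we let $[\nabla u](V)$ denote the essential range of $\nabla u$ in $V$, that is, the set of $q$ such that $\{x \in V : |\nabla u(x) - q| < \delta\}$ has positive measure for every $\delta > 0$. We identify $\R^3$ with $\R^3 \times \{0\} \subset \R^n$. Our main result is:

\begin{thm}\label{Nowhere}
Let $n \geq 4$ and $\eps > 0$, and let $\Omega \subset \R^3$ be open and convex with $0 \in \Omega$. There exist a strictly convex function $F$ on $\R^n$ with $|F(p) - |p|^2/2| \leq \eps(1+|p|)$, and a continuous minimizer $u$ of (\ref{Functional}), such that
$$[\nabla u](V) = \overline{\Omega} \quad \text{for every nonempty open set } V \subset B_1.$$
\end{thm}

\noindent If $\Omega$ is a ball, then $u$ is Lipschitz and $\nabla u$ is discontinuous at every point. If $\Omega = \R^3$, then $u$ is not Lipschitz in any open set.

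The integrand in Theorem \ref{Nowhere} is $C^1$ except for a corner along one hyperplane. We can remove the corner if we give up a set of small measure:

\begin{thm}\label{C1Thm}
Let $n \geq 4$. There is a strictly convex function $F \in C^1(\R^n)$ with the following property. For every $\eps > 0$ there exist a Lipschitz solution $u$ of (\ref{EL}) in $B_1$ and a set $\Sigma \subset B_1$ with $|B_1 \setminus \Sigma| < \eps$, such that $[\nabla u](V)$ has diameter at least $1/4$ for every open set $V \subset B_1$ that meets $\Sigma$.
\end{thm}

\begin{rem}
The key step in \cite{LT} is that a planar solution which is uniformly close to a linear function has gradient uniformly close to a constant. The solutions $v_k$ in the proof of Theorem \ref{C1Thm} show that this is false for $n \geq 4$.
\end{rem}

Our third result concerns the anisotropic perimeter $\int_{\partial^*\mathcal{E}}\Psi(\nu)\,d\mathcal{H}^n$ of a set $\mathcal{E} \subset \R^{n+1}$, where $\Psi$ is a norm and $\nu$ is the outer unit normal. If $\Psi$ is smooth and uniformly convex, minimizing boundaries are smooth away from a closed $\mathcal{H}^{n-2}$-null set (\cite{A}, \cite{SSA}). We show:

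\begin{thm}\label{Perimeter}
Let $n \geq 4$. There are strictly convex norms $\Psi$ on $\R^{n+1}$, arbitrarily close to the Euclidean norm, for which the following holds. The subgraph $\mathcal{E}$ of some continuous function minimizes the $\Psi$-perimeter in the slab $\{|x_4| < 1\}$ under compactly supported perturbations, and no point of $\partial\mathcal{E}$ has a neighborhood in which $\partial \mathcal{E}$ is a Lipschitz graph, in any direction.
\end{thm}

\subsection{The Case $n = 3$ and Equations with a Right Side}
We call a function $G$ on $\R^3$ \emph{admissible} if it is $C^1$, strictly convex, and satisfies $|G| \leq C(1+|p|^2)$ for some $C$. We call it \emph{regular} if in addition it is smooth and $D^2G > 0$. Let $\T = \R^3/\mathbb{Z}^3$. The results above rest on the following one, and on its proof.

\begin{thm}\label{Source}
Let $G_0$ be regular, let $\Omega \subset \R^3$ be open and convex with $0 \in \Omega$, and let $\eps \in (0,1)$. There exist an admissible $G$ and a function $u \in C(\T) \cap H^1(\T)$ such that:
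\begin{enumerate}
\item[(i)] $|G - G_0| \leq \eps$, $G = G_0$ outside $\Omega$, and $G - G_0 \to 0$ at infinity;
\item[(ii)] $L_Gu = f$ in the sense of distributions, where $\|f\|_{L^\infty(\T)} \leq \eps$;
\item[(iii)] $[\nabla u](V) = \overline{\Omega}$ for every nonempty open set $V \subset \T$.
\end{enumerate}
\end{thm}

The idea is to move the gradient along a segment, on smaller and smaller sets, while keeping $L_Gu$ small. After a small perturbation, $G$ is piecewise affine along the segment. A fine oscillation in one variable moves the gradient across an affine piece at almost no cost. The difficulty is to cross the wall between two pieces, where the flux $\nabla G$ jumps by a definite amount. We do this by bending the wall slightly, and by placing a very steep harmonic saddle in the two transverse variables. The saddle confines the crossing to a thin slab, across which the missing flux can be supplied by solving an ODE.

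To pass to $\R^4$ we absorb $f$ into the flux in a fourth direction. The maximum principle for the derivatives of $u$ explains the need for such a direction: without a right side, the extreme values of $\nabla u$ must be carried out to the boundary. An extra variable plays a related role in the example of Giaquinta \cite{G}.

\begin{rem}
We leave two questions open. We do not settle (\ref{Question}) for $n = 3$ with zero right side, because our construction uses all three variables to cross a wall. We also do not determine whether one can take $\Sigma = B_1$ in Theorem \ref{C1Thm}.
\end{rem}

\section{Proof of Theorem \ref{Source}}\label{Construction}

\subsection{Preliminaries}
We begin with three tools. The first is a smooth maximum. Fix a smooth convex function $H$ on $\R$ with $H = 0$ on $(-\infty,1]$ and $H(s) = s-2$ on $[3,\infty)$. For $\eta > 0$ let
$$\max\nolimits_\eta(\alpha,\beta) := \alpha + \eta H\left(\frac{\beta-\alpha}{\eta}\right).$$
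This is convex and nondecreasing in each variable, so $\max_\eta$ of two smooth convex functions is smooth and convex. It lies between $\max\{\alpha,\beta-2\eta\}$ and $\max\{\alpha,\beta\}$. It equals $\alpha$ when $\beta \leq \alpha+\eta$, and it equals $\beta - 2\eta$ when $\beta \geq \alpha+3\eta$.

The second tool is a version of the classical example of a function with bounded Laplacian and unbounded Hessian. It holds in any dimension.

\begin{lem}\label{Hessian}
Let $G$ be smooth and let $u$ be smooth near $x_0$. Let $P$ be a polynomial of degree at most two with the same value and gradient as $u$ at $x_0$. Assume that $|L_Gu(x_0)| < \Lambda$ and $|L_GP(x_0)| < \Lambda$. Then $u$ can be modified in an arbitrarily small ball around $x_0$, by an amount that is arbitrarily small in $C^1$, to a smooth function $\tilde{u}$ that equals $P$ near $x_0$ and satisfies $|L_G\tilde{u}| < \Lambda$ in this ball.
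\end{lem}
\begin{proof}
Assume that $x_0 = 0$. Let $\zeta: \R \to [0,1]$ be smooth, with $\zeta = 1$ on $(-\infty,-2]$ and $\zeta = 0$ on $[-1,\infty)$. The function $\zeta_k(x) = \zeta(k^{-1}\log|x|)$ equals $1$ near the origin, vanishes outside $B_{e^{-k}}$, and satisfies $|x||\nabla\zeta_k| + |x|^2|D^2\zeta_k| \leq C/k$. Let $\tilde{u} = u + \zeta_k(P-u)$. Since $P - u$ vanishes to second order, $\tilde{u} - u \to 0$ in $C^1$ as $k \to \infty$, and
$$D^2\tilde{u} = (1-\zeta_k)D^2u + \zeta_kD^2P + O(1/k).$$
Hence $L_G\tilde{u} = (1-\zeta_k)L_Gu(0) + \zeta_kL_GP(0) + o(1)$ uniformly in $B_{e^{-k}}$.
\end{proof}

The third tool says that solutions with bounded right side survive small uniform changes of the integrand. We prove it in the Appendix.

\begin{lem}\label{Stability}
Let $G$ be regular, let $K \subset \R^3$ be compact and convex, and let $u$ be Lipschitz on $\T$ with $\nabla u \in K$ and $\|L_Gu\|_{L^\infty} < \Lambda \leq 1$. For all $\delta > 0$ and $d \in (0,1/8)$ there exists $\theta > 0$ with the following property. If $\tilde{G}$ is admissible, $\phi$ is Lipschitz on $\T$, and
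$$|\tilde{G} - G| \leq \theta, \qquad |\phi - u| \leq \theta, \qquad \nabla\phi \in K,$$
then there is a Lipschitz function $w$ on $\T$ such that:
\begin{enumerate}
\item[(i)] $\nabla w \in K$, $|L_{\tilde{G}}w| \leq \Lambda$, and $\|w-u\|_{L^\infty} + \|\nabla w - \nabla u\|_{L^2} \leq \delta$;
\item[(ii)] $w(x_0) = \phi(x_0)$ whenever $\phi$ is affine in $B_d(x_0)$;
\item[(iii)] if $B$ is a ball, $w = \phi$ on $\partial B$, and $|L_{\tilde{G}}\phi| \leq \Lambda$ in $B$, then $w = \phi$ in $B$.
\end{enumerate}
If $\tilde{G}$ is regular and $\phi$ is smooth, there is also a smooth function satisfying (i).
\end{lem}

\subsection{Crossing One Wall}
In this subsection we write $x = (y,t)$ with $y = (x_1,x_2)$ and $t = x_3$, and $p' = (p_1,p_2)$. For $A > 2$ and $\eta > 0$ consider the smooth convex function
\begin{equation}\label{Model}
G_{A,\eta}(p) := \max\nolimits_\eta\left(\frac{|p'|^2}{2},\ \frac{|p'|^2}{2} + p_3 - \frac{p_2^2}{A}\right) = \frac{|p'|^2}{2} + \eta H(\Theta),
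\end{equation}
where $\Theta := \eta^{-1}(p_3 - p_2^2/A)$. It is a smoothing of $|p'|^2/2 + (p_3)_+$ in which the wall $\{p_3 = 0\}$ has been bent. Its Euler-Lagrange operator is
\begin{equation}\label{ModelOp}
Lu = \Delta_yu - \frac{2}{A}\,\partial_2(m\,\partial_2u) + \partial_tm, \qquad m := H'(\Theta(\nabla u)).
\end{equation}
In particular $Lu = \Delta_yu$ wherever $\Theta(\nabla u) < 1$, and so wherever $\partial_tu \leq 0$. The following lemma is the heart of the paper.

\begin{lem}\label{Wall}
Let $a,b,r,\eps > 0$. There exist $A > 2$, $0 < \eta < \min\{\eps, b/4\}$ and $\varphi \in C^\infty_0(B_r)$ such that $u = -at + \varphi$ satisfies
\begin{equation}\label{Good}
|Lu| < \eps, \qquad \dist(\nabla u, [-ae_3, be_3]) < \eps,
\end{equation}
and $\nabla u \equiv be_3$ in some ball.
\end{lem}

\begin{proof}
We will use twice that for any $\alpha,\beta > 0$ there is $\chi \in C^\infty_0(\R)$ with $-\alpha \leq \chi' \leq \beta$ and $\chi' = \beta$ on an open interval. Replacing $\chi(t)$ by $\lambda\chi(t/\lambda)$, we can make its support and $\sup|\chi|$ as small as we like.

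\vspace{2mm}

{\bf Step 1: Reaching the wall.} Let $\psi \in C^\infty_0(\{|y| < r/2\})$ satisfy $0 \leq \psi \leq 1$, with $\psi = 1$ near $0$. Take $\chi$ supported in $(-r/4,r/4)$, with $-\eps/2 \leq \chi' \leq a$ and $\chi' = a$ on an open interval $I$. Let
$$u^1 := -at + \psi(y)\chi(t).$$
Then $-a-\eps/2 \leq \partial_tu^1 \leq 0$, and $u^1$ is constant on $\{\psi = 1\} \times I$. We take $\sup|\chi|$ so small that $|\nabla_yu^1| + |\Delta_yu^1| < \eps/4$.

\vspace{2mm}

{\bf Step 2: The crossing profile and the choice of $A$.} Fix $t_0 \in I$ and a function $c(\xi,t) \in C^\infty_0((-1,1)\times I)$ with $c = 4(t-t_0)$ near $(0,t_0)$. Let
$$m_0(\xi,z,t) := H'(c_t(\xi,t) - z^2),$$
which has compact support. Define $V(\xi,z,t)$ by
\begin{equation}\label{Corrector}
V_{zz} = 2\,\partial_z(zm_0) - \partial_tm_0, \qquad V = V_z = 0 \text{ on } \{z = 0\}.
\end{equation}
Then $V$ is smooth, it vanishes when $(\xi,t)$ is outside the support of $c$, and it is affine in $z$ for large $|z|$. Thus $V$ and its derivatives are $O(1+|z|)$, and the derivatives that involve $z$ are bounded. For $A \geq 1$ let
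$$\Theta_A := c_t + \frac{V_t}{A} - \left(z + \frac{V_z}{A}\right)^2, \qquad m_A := H'(\Theta_A),$$
$$R_A := V_{zz} - 2\,\partial_z\left[m_A\left(z + \frac{V_z}{A}\right)\right] + \partial_tm_A.$$
By the growth bounds on $V$, there is $Z$ independent of $A$ such that $m_A$, $m_0$ and $R_A$ vanish for $|z| \geq Z$. For $|z| \leq Z$ we have $m_A \to m_0$ in $C^1$ as $A \to \infty$. It follows from (\ref{Corrector}) that $R_A \to 0$ uniformly. We now fix $A > 2$ such that $|R_A| < \eps/2$.

\vspace{2mm}

{\bf Step 3: The saddle.} Let $P(y) = A(x_2^2 - x_1^2)/2$. We apply Lemma \ref{Hessian} in the plane, to the Laplace operator and the zero function. This gives $w \in C^\infty_0(\R^2)$ supported in $\{\psi = 1\}$, with $|\Delta w| < \eps/2$ and $\|w\|_{C^1}$ as small as we like, such that $w = P$ on $[-\rho,\rho]^2$ for some $\rho > 0$. Let $\zeta \in C^\infty_0(-r/2,r/2)$ satisfy $0 \leq \zeta \leq 1$, with $\zeta = 1$ on $[-r/4,r/4]$, and let
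$$u^2 := u^1 + \zeta(t)w(y).$$
Where $\zeta' \neq 0$ we have $\partial_tu^1 = -a$. Hence, for $\|w\|_{C^1}$ small, we still have $\partial_tu^2 \leq 0$ everywhere, and $u^2$ satisfies (\ref{Good}) for every $\eta > 0$. In the box $Q := (-\rho,\rho)^2\times I$ we have $u^2 = P(y) + \text{const}$.

\vspace{2mm}

{\bf Step 4: Crossing.} Let $\gamma \in C^\infty_0(-1,1)$ equal $1$ on $[-1/2,1/2]$. For small $s > 0$ we set $\eta := As^2$, $\xi := x_1/\rho$, $z := x_2/s$, and
$$u^3 := u^2 + s^2\,\gamma(x_2/\rho)\,\big(Ac(\xi,t) + V(\xi,z,t)\big).$$
The added term is compactly supported in $Q$. In this step the constants in $O(\cdot)$ may depend on everything chosen so far, but not on $s$. Since $|z| \leq \rho/s$ in $Q$, we have $\nabla u^3 = \nabla u^2 + O(s)$.

In $Q \cap \{|x_2| \leq \rho/2\}$ we compute
$$\partial_2u^3 = As\left(z + \frac{V_z}{A}\right), \qquad \partial_tu^3 = As^2\left(c_t + \frac{V_t}{A}\right), \qquad \Delta_yu^3 = V_{zz} + \frac{s^2}{\rho^2}(Ac+V)_{\xi\xi}.$$
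Thus $\Theta(\nabla u^3) = \Theta_A$, and (\ref{ModelOp}) gives
$$Lu^3 = R_A + O(s).$$
In $Q \cap \{|x_2| \geq \rho/2\}$ we have $\eta\,\Theta(\nabla u^3) = -Ax_2^2 + O(s) < 0$ and $V_{zz} = 0$ for small $s$, so $Lu^3 = \Delta_yu^3 = O(s)$. We conclude that $u^3$ satisfies (\ref{Good}) when $s$ is small. We fix such an $s$, for which also $\eta < \min\{\eps,b/4\}$. At the point $x_0 = (0,0,t_0)$ we have $\nabla u^3 = 4\eta e_3$, so $\Theta = 4$. The gradient has crossed the wall.

\vspace{2mm}

{\bf Step 5: Leaving the wall.} By Lemma \ref{Hessian} we may modify $u^3$, preserving (\ref{Good}), so that $\nabla u^3 \equiv 4\eta e_3$ in a small ball around $x_0$. In this ball we add a function $\tilde\psi(y)\tilde\chi(t)$ as in Step 1, where now $-\eta/2 \leq \tilde\chi' \leq b - 4\eta$ and $\tilde\chi' = b-4\eta$ on an interval. Call the result $u$. If $\sup|\tilde\chi|$ is small, then $\Theta(\nabla u) > 3$ in the ball, so there $m = 1$ and
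$$Lu = \tilde\chi\,\big(\partial_1^2\tilde\psi + (1-2/A)\,\partial_2^2\tilde\psi\big).$$
Taking $\sup|\tilde\chi|$ smaller if necessary we obtain (\ref{Good}), and $\nabla u \equiv be_3$ in some ball.
\end{proof}

\subsection{Moving Along a Segment}
We next apply Lemma \ref{Wall} finitely many times, to move the gradient by a definite amount with an arbitrarily small change in the integrand.

\begin{prop}\label{Spike}
Let $G$ be regular, let $U \subset \R^3$ be bounded, open and convex, let $p^0,p^1 \in U$, and let $\eps,r > 0$. There exist a regular $\tilde{G}$ and $\varphi \in C^\infty_0(B_r)$ such that $|\tilde{G} - G| \leq \eps$, $\tilde{G} = G$ outside $U$, and $u = p^0\cdot x + \varphi$ satisfies
$$|L_{\tilde{G}}u| < \eps, \qquad \nabla u \in U, \qquad \nabla u \equiv p^1 \text{ in some ball}.$$
\end{prop}

\begin{proof}
After a translation and a rotation in $p$, we may assume that $p^0 = 0$ and that $p^1$ is a positive multiple of $e_3$. Let $S = [p^0,p^1]$. Choose $d > 0$ with $\{\dist(\cdot,S) \leq d\} \subset U$, and $\mu > 0$ with $D^2G \geq 4\mu I$ in $U$. Let $\theta = \min\{\eps/5, \mu d^2/4\}$.

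For $0 \leq j \leq N$ let $q_j = jp^1/N$, and let $l_j$ be the affine function tangent to $G$ at $q_j$. We take $N$ so large that $\max_jl_j > G - \theta$ on $S$. By strict convexity, $l_{j+1} - l_j$ is strictly increasing in $p_3$, negative at $q_j$ and positive at $q_{j+1}$. Let $W_j$ be the open $\sigma$-neighborhood of $[q_0,q_j]$, with $\sigma < d$ so small that
\begin{equation}\label{Order}
l_{j+1} + \mu|p'|^2 < l_j \text{ in } W_j \text{ for } j < N, \qquad \max_jl_j > G - \theta \text{ in } W_N.
\end{equation}

We construct by induction smooth convex functions $M_j$, positive definite quadratic forms $Q_j(p') \leq \mu|p'|^2$, constants $0 \leq c_j \leq j\theta/N$, and functions $u_j \in C^\infty_0(B_r)$, such that:
\begin{enumerate}
\item[(a)] $\max_{i \leq j}l_i - c_j \leq M_j \leq \max_{i\leq j}l_i + \mu|p'|^2$ in $\R^3$;
\item[(b)] $M_j = l_j + Q_j - c_j$ in a neighborhood of $[q_j,q_N]$;
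\item[(c)] $|L_{M_j}u_j| < \eps$, $\nabla u_j \in W_j$, and $\nabla u_j \equiv q_j$ in some ball $D_j \subset B_r$.
\end{enumerate}
To start, take $Q_0 = \mu|p'|^2$, $M_0 = l_0 + Q_0$, $c_0 = 0$ and $u_0 = 0$.

Assume that step $j < N$ is complete. Let $\bar{q}$ be the point of $[q_j,q_{j+1}]$ where $l_j = l_{j+1}$. Introduce affine coordinates $\tilde{p} = T(p - \bar{q})$ in which $\tilde{p}'$ is a linear function of $p'$ and
$$Q_j = |\tilde{p}'|^2/2, \qquad l_{j+1} - l_j = \tilde{p}_3.$$
The segment $[q_j,q_{j+1}]$ becomes $[-ae_3,be_3]$ for some $a,b > 0$. This change of variables is compatible with the equation. Indeed, if $M(p) - \tilde{M}(\tilde{p})$ is affine, $\tilde{x} = (T^t)^{-1}x$, and $u(x) = \bar{q}\cdot x + \tilde{u}(\tilde{x})$, then
$$T(\nabla u(x) - \bar{q}) = \nabla\tilde{u}(\tilde{x}), \qquad L_Mu(x) = L_{\tilde{M}}\tilde{u}(\tilde{x}).$$
We apply Lemma \ref{Wall} in the new coordinates, with very small radius and error, and we add a translate of the resulting perturbation to $u_j$ inside $D_j$. Call the sum $u_{j+1}$. We choose the error less than $\min\{\eps, \theta/(2N)\}$, and so small that $\nabla u_{j+1}(D_j)$ lies both in $W_{j+1}$ and in the neighborhood from (b). With $A$ and $\eta$ given by the lemma, let
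$$Q_{j+1} := Q_j - \tilde{p}_2^2/A, \qquad c_{j+1} := c_j + 2\eta, \qquad M_{j+1} := \max\nolimits_\eta(M_j,\ l_{j+1} + Q_{j+1} - c_j).$$

Property (a) follows from the bounds on $\max_\eta$. Property (b) holds because the second argument of $\max_\eta$ exceeds the first by at least $b > 3\eta$ on $[q_{j+1},q_N]$. For (c), note that $M_{j+1} = M_j$ in $W_j$ by (a) and (\ref{Order}), so the equation is unchanged outside $D_j$. Near $\nabla u_{j+1}(D_j)$, the function $M_{j+1}$ differs from $G_{A,\eta}(\tilde{p})$ by an affine function, so Lemma \ref{Wall} applies inside $D_j$. This completes the induction.

It remains to glue $M := M_N$ to $G$. In $U$ we have $l_i \leq G - 2\mu|p-q_i|^2$ and $|p'| \leq |p - q_i|$. Hence (a) and (\ref{Order}) give
$$M \leq G - \mu\dist(\cdot,S)^2 \text{ in } U, \qquad M \geq G - 2\theta \text{ in } W_N.$$
Let $\hat{G} := \max_\theta(G, M + 5\theta)$ in $U$. Then $G \leq \hat{G} \leq G + 5\theta$, with $\hat{G} = M + 3\theta$ in $W_N$ and $\hat{G} = G$ where $\dist(\cdot,S) \geq d$. Extended by $G$ outside $U$, it is smooth and convex, and $L_{\hat{G}}u_N = L_Mu_N$. We finish by taking $\varphi = u_N$ and $\tilde{G} = (1-\lambda)\hat{G} + \lambda G$, with $\lambda > 0$ small.
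\end{proof}

\subsection{Proof of Theorem \ref{Source}}
We will obtain $G$ as the uniform limit of regular functions $G_k$, where each increment can be made as small as we wish once the previous terms are known. We can therefore ensure that $\sup|G - G_k|$ is less than any positive number chosen at stage $k$. The same will hold for the solutions $u_k$, in $C(\T) \cap H^1(\T)$.

We first observe that such a limit can be made admissible. Write $\delta^2_hG(p) = G(p+h) + G(p-h) - 2G(p)$. Since $G_k$ is regular, there is $t_k > 0$ such that for $|p| \leq k$ we have
\begin{equation}\label{Admissible}
\delta^2_hG_k(p) > 0 \text{ when } 1/k \leq |h| \leq k, \qquad \delta^2_hG_k(p) < t_k/k \text{ when } |h| = t_k.
\end{equation}
These are strict inequalities on compact sets, so we can ensure that $G$ satisfies them for every $k$. The first makes $G$ strictly convex. The second implies that the one-sided directional derivatives of $G$ in opposite directions sum to zero, so $G$ is differentiable, and hence $C^1$.

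\begin{proof}[{\bf Proof of Theorem \ref{Source}}]
Let $(D_k,q_k)$, $k \geq 1$, list infinitely many times each pair consisting of a ball from a countable base of $\T$ and a point from a countable dense subset of $\Omega$. Fix $0 < \Lambda_0 < \Lambda_1 < \dots < \eps$, and let $u_0 = 0$. We construct regular $G_k$ and smooth $u_k$ on $\T$ such that $G_k - G_0$ has compact support in $\Omega$, $\nabla u_k \in \Omega$, $|L_{G_k}u_k| < \Lambda_k$, and, for $k \geq 1$,
\begin{equation}\label{Hit}
|\{x \in D_k : |\nabla u_k(x) - q_k| < 1/k\}| > 0.
\end{equation}

Assume that $G_{k-1}$ and $u_{k-1}$ are given. By Lemma \ref{Hessian} there is a smooth function $\bar{u}$, as close as we like to $u_{k-1}$ in $C^1$, that is affine in a ball $B_{3d}(x_0) \subset D_k$ with $d < 1/8$, and satisfies $\nabla\bar{u} \in \Omega$ and $|L_{G_{k-1}}\bar{u}| < \Lambda_{k-1}$. Choose a bounded open convex set $U$, containing $q_k$ and $\nabla\bar{u}(\T)$, with $K := \overline{U} \subset \Omega$. Let $\theta$ be given by Lemma \ref{Stability} for $G_{k-1}$, $K$, $\bar{u}$, $\Lambda_{k-1}$, $d$ and a small $\delta$. We may decrease $\theta$ as we wish.

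Apply Proposition \ref{Spike} with $p^0 = \nabla\bar{u}(x_0)$, $p^1 = q_k$, error $\min\{\theta,\Lambda_{k-1}\}$, and a radius $r < d$. Let $G_k$ be the resulting integrand, and let $\phi = \bar{u} + \varphi(\cdot - x_0)$. Since $|\varphi| \leq r\operatorname{diam}U$, we have $|\phi - \bar{u}| \leq \theta$ for small $r$. Let $w$ be given by Lemma \ref{Stability} for $G_k$ and $\phi$. By part (ii) we have $w = \phi$ on $\partial B_{2d}(x_0)$, and by part (iii) we have $w = \phi$ in $B_{2d}(x_0)$. In particular $\nabla w \equiv q_k$ in a ball inside $D_k$.

To restore smoothness we use the last assertion of Lemma \ref{Stability}. We take $G_k$ for both integrands, $w$ in place of $u$, a mollification of $w$ in place of $\phi$, and any $\Lambda \in (\Lambda_{k-1},\Lambda_k)$. This gives a smooth $u_k$, as close as we like to $w$ in $C(\T) \cap H^1(\T)$, with $\nabla u_k \in K$ and $|L_{G_k}u_k| < \Lambda_k$. Since (\ref{Hit}) is an open condition in $H^1$, the step is complete.

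The increments $G_k - G_{k-1}$ and $u_k - u_{k-1}$ are as small as we like. We can thus arrange that $G_k$ converges uniformly to an admissible $G$ satisfying (i), and that $u_k$ converges in $C(\T) \cap H^1(\T)$ to a function $u$ that satisfies (\ref{Hit}) for every $k$. As $\nabla u \in \overline{\Omega}$ almost everywhere, this gives (iii). By convexity, $\nabla G_k \to \nabla G$ locally uniformly and $|\nabla G_k| \leq C(1+|p|)$ with $C$ independent of $k$. Hence $\nabla G_k(\nabla u_k) \to \nabla G(\nabla u)$ in $L^2$, and (ii) follows.
\end{proof}

\section{Proofs of Theorems \ref{Nowhere} and \ref{Perimeter}}\label{Lifting}
From now on we write $x = (x',x'')$ and $p = (p',p'')$, with $x',p' \in \R^3$ and $x'',p'' \in \R^{n-3}$. We regard functions on $\T$ as periodic functions of $x'$.

\subsection{Proof of Theorem \ref{Nowhere}}
\begin{proof}
We may assume that $\eps < 1$. Let $G$, $u$ and $f$ be given by Theorem \ref{Source} with $G_0 = |p'|^2/2$. The function
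$$F(p) := G(p') + \frac{|p''|^2}{2} + \eps|p_4|$$
is strictly convex and satisfies the required bound. Consider the vector field
$$\sigma(x) := \big(\nabla G(\nabla u(x')),\ -x_4f(x'),\ 0,\dots,0\big) \in L^2(B_1).$$
It is divergence free. Since $|x_4f| \leq \eps$ in $B_1$, it is a subgradient of $F$ at $(\nabla u,0)$ almost everywhere. Thus, for $\varphi \in H^1_0(B_1)$,
$$E(u+\varphi) - E(u) \geq \int_{B_1}\sigma\cdot\nabla\varphi\,dx = 0.$$
The statement about the essential range is part (iii) of Theorem \ref{Source}.
\end{proof}

\subsection{Proof of Theorem \ref{Perimeter}}
\begin{proof}
Apply Theorem \ref{Source} with $G_0 = (1+|p'|^2)^{1/2}$, $\Omega = \R^3$ and small $\eps$. On $\R^3 \times \R$ define
$$\Phi(\xi,s) := |s|\,G(-\xi/s) \text{ for } s \neq 0, \qquad \Phi(\xi,0) := |\xi|.$$
This function is even, continuous, one-homogeneous, and positive away from the origin. It is convex in each of the half-spaces $\{\pm s \geq 0\}$. For $p' \neq 0$ the convex function $t \mapsto G(tp') - t|p'|$ tends to zero as $t \to \infty$, so it is nonnegative. It follows that $\Phi(\xi,s) \geq |\xi|$. Hence $\Phi$ has a supporting linear function at each point of $\{s = 0\}$, and it is globally convex. By the strict convexity of $G$ and of the Euclidean norm, $\Phi$ is affine only on segments that lie on lines through the origin. Thus $\Phi$ is a strictly convex norm, and so is
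$$\Psi(\xi,\xi'',s) := \big(\Phi(\xi,s)^2 + |\xi''|^2\big)^{1/2} + \eps|\xi_4|$$
on $\R^3\times\R^{n-3}\times\R$. On the unit sphere we have $|\Psi - 1| \leq 2\eps$.

Let $\mathcal{E} = \{x_{n+1} < u(x')\}$, which has locally finite perimeter since $u \in H^1$. Let
$$X := \big(-\nabla G(\nabla u),\ x_4f,\ 0,\dots,0,\ G(\nabla u) - \nabla u\cdot\nabla G(\nabla u)\big).$$
The first three components of $X$, together with the last, form $\nabla\Phi(-\nabla u,1)$. Hence in the slab we have $X\cdot\nu \leq \Psi(\nu)$ for all $\nu$, with equality at $\nu = (-\nabla u,0,1)$. Moreover $X$ is independent of $x_{n+1}$ and is divergence free.

Let $\mathcal{E}'$ have locally finite perimeter and agree with $\mathcal{E}$ outside a compact subset of the slab. Let $\zeta \geq 0$ be smooth and compactly supported in the slab, with $\zeta = 1$ near this set. Then
$$\int_{\partial^*\mathcal{E}}\zeta\,\Psi(\nu)\,d\mathcal{H}^n = \int_{\mathcal{E}}X\cdot\nabla\zeta = \int_{\mathcal{E}'}X\cdot\nabla\zeta \leq \int_{\partial^*\mathcal{E}'}\zeta\,\Psi(\nu)\,d\mathcal{H}^n.$$
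For the first equality, integrate in $x_{n+1}$ and test the equation $\dv X = 0$ with $\int_{-\infty}^{u}\zeta\,dx_{n+1}$. For the inequality, mollify $X$ and use the divergence theorem. We conclude that $\mathcal{E}$ is a minimizer.

Finally, suppose that $\partial\mathcal{E}$ is a Lipschitz graph near one of its points. Then, almost everywhere nearby, $\nu\cdot e \geq c > 0$ for some fixed vector $e$. On the other hand $u$ is continuous and $[\nabla u](V) = \R^3$ for every open $V$. The essential range of $\nu$ near this point therefore contains both $e_1$ and $-e_1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{C1Thm}}\label{C1Section}
It suffices to treat $n = 4$, since we can add $p_i^2/2$ to $F$ for each further variable. We write $t = x_4$ and $r_k = 2^{-k}$. The plan is to replace the corner $|p_4|$ by a $C^1$ function that is so close to having a corner that certain solutions still vanish outside thin cylinders. We can then place many of these solutions side by side.

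\subsection{Compactly Supported Solutions in Three Dimensions}
\begin{lem}\label{Bumps}
There is an admissible $G$ with $G(0) = 0$, $\nabla G(0) = 0$ and $G \geq |p'|^2/4 - C$, for which the following holds. For each $k \geq 4$ there are a Lipschitz function $w_k$ on $\T$ that vanishes outside $B_{r_k}$, and points $a_k \neq b_k$ in $B_{r_k}$, with
$$|\nabla w_k| \leq 2, \qquad |L_Gw_k| \leq r_k, \qquad w_k(a_k) - w_k(b_k) \geq |a_k-b_k|/2.$$
\end{lem}
\begin{proof}
Let $G_3 = |p'|^2/2$. Given $G_{k-1}$, apply Proposition \ref{Spike} with $U = B_2$, $p^0 = 0$ and $p^1 = e_1$. We obtain a regular $G_k$, as close as we like to $G_{k-1}$, and $\varphi_k \in C^\infty_0(B_{r_k/2})$ with $|\nabla\varphi_k| < 2$ and $|L_{G_k}\varphi_k| < r_k$. There are points $a_k \neq b_k$ in $B_{r_k/2}$ with $\varphi_k(a_k) - \varphi_k(b_k) = |a_k-b_k|$.

Let $\theta_k$ be given by Lemma \ref{Stability} for $G_k$ and $u = \varphi_k$, with $K = \overline{B_2}$, $\Lambda = r_k$, $d = r_k/2$ and $\delta = |a_k-b_k|/4$. Using (\ref{Admissible}), we arrange that $G_k$ converges uniformly to an admissible $G$ with $|G - G_k| \leq \theta_k$ for every $k$. Parts (i) and (ii) of Lemma \ref{Stability}, with $\tilde{G} = G$ and $\phi = \varphi_k$, give $w_k$. Subtracting an affine function from $G$ does not change $L_G$, so we can normalize $G$ at the origin.
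\end{proof}

\subsection{Solutions Supported in Thin Cylinders}
The Legendre transform $G^*$ is $C^1$ and satisfies $\nabla G(\nabla G^*(y)) = y$. It vanishes at the origin, and it is positive elsewhere because $\nabla G(0) = 0$. Hence the numbers
$$m_j := r_j^{-1}\min_{|y| = r_j^2}G^*(y)$$
are positive and tend to zero. Choose an odd, continuous, strictly increasing function $\omega$ on $\R$, with $\omega(s) = s$ for $|s| \geq 1$, such that
\begin{equation}\label{Omega}
\omega(3r_{k-1}) \leq \min\{m_k,\ |a_k-b_k|/8\} \quad \text{for all } k \geq 4.
\end{equation}
Let
$$J(s) := \int_0^s\omega^{-1}(\tau)\,d\tau, \qquad F(p) := G(p') + J(p_4).$$
Then $F$ is $C^1$ and strictly convex, with quadratic growth from above and below, and $\nabla F(0) = 0$. Since $\nabla F$ is strictly monotone, weak subsolutions and supersolutions of (\ref{EL}) obey the comparison principle. For $\lambda > 0$, the function $h_\lambda(t) := \int_{|t|}^1\omega(\lambda s)\,ds$ on $[-1,1]$ satisfies
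$$(J'(\pm h_\lambda'))' = \mp\lambda, \qquad 0 \leq h_\lambda(t) \leq \omega(\lambda)(1-|t|).$$

\begin{lem}\label{Cylinder}
For each $k \geq 4$ there is a solution $v_k$ of (\ref{EL}) in $\R^3\times(-1,1)$ that vanishes for $|x'| \geq 3r_k$ and satisfies $|\nabla v_k| \leq 3$ and
$$v_k(a_k,t) - v_k(b_k,t) \geq |a_k-b_k|/4 \quad \text{for all } t.$$
\end{lem}
\begin{proof}
Let $v$ minimize $\int F(\nabla v)$ on $\T\times(-1,1)$, with $v = w_k$ at $t = \pm1$. The functions $w_k + h_{r_k}$ and $w_k - h_{r_k}$ are a supersolution and a subsolution, so
\begin{equation}\label{Close}
|v - w_k| \leq h_{r_k}(t) \leq \omega(r_k)(1-|t|).
\end{equation}
Comparing $v$ with its translates in $x'$ gives $|\nabla_{x'}v| \leq 2$. Comparing it with its translates in $t$ and using (\ref{Close}) gives $|\partial_tv| \leq \omega(r_k) \leq 1$. The inequality at $a_k$ and $b_k$ follows from (\ref{Omega}) and (\ref{Close}).

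Let $R_k = r_k$ and $R_{j+1} = R_j + r_j$ for $j \geq k$, and let $|x'|$ denote the distance to the origin in $\T$. We claim that $|v| \leq m_j$ for $|x'| \geq R_j$. For $j = k$ this follows from (\ref{Omega}) and (\ref{Close}). Assume that it holds for $j$, and let $|y| \geq R_{j+1}$. In $B_{r_j}(y)\times(-1,1)$ the functions
$$W^\pm := \pm\Big(r_j^{-1}G^*\big(\pm r_j(x'-y)\big) + h_{3r_j}(t)\Big)$$
solve (\ref{EL}). We have $\pm W^\pm \geq m_j \geq |v|$ on the lateral boundary, and $\pm W^\pm \geq 0 = v$ at $t = \pm1$. Hence $W^- \leq v \leq W^+$, and so $|v(y,t)| \leq \omega(3r_j) \leq m_{j+1}$. This proves the claim.

Since $R_j < 3r_k < 1/2$ and $m_j \to 0$, we have $v = 0$ for $|x'| \geq 3r_k$. We let $v_k$ equal $v$ in $B_{3r_k}\times(-1,1)$, and zero elsewhere.
\end{proof}

\subsection{Proof of Theorem \ref{C1Thm}}
\begin{proof}
Choose disjoint closed balls $D_i = \overline{B_{4r_{k_i}}(y_i)} \subset \R^3$, with $k_i \to \infty$, whose union is dense in $\R^3$ and has measure less than $\eps/2$. This can be done by running through a dense sequence of points, and centering a small new ball at each point that is not yet covered. Let
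$$u(x',t) := \sum_i v_{k_i}(x'-y_i,t), \qquad \Sigma := \{x \in B_1 : x' \notin \cup_iD_i\}.$$
The terms of the sum have disjoint supports, so $u$ is Lipschitz. As $\nabla F(0) = 0$, the field $\nabla F(\nabla u)$ is the boundedly convergent sum of the corresponding divergence-free fields. Thus $u$ solves (\ref{EL}).

We have $|B_1\setminus\Sigma| < \eps$. If $(x',t) \in \Sigma$, then every neighborhood of $x'$ meets infinitely many of the balls $D_i$, and hence contains one of them. Over the outer part of this ball $\nabla u$ vanishes. Over its inner part, Lemma \ref{Cylinder} gives $\operatorname{ess\,sup}|\nabla u| \geq 1/4$ on every interval of values of $t$. This completes the proof.
\end{proof}

\section{Appendix}
Here we prove Lemma \ref{Stability}. We obtain $w$ by penalizing the distance to $\phi$. The gradient bound comes from the classical comparison with translates. The barriers, like those in Lemma \ref{Cylinder}, are built from the Legendre transform, as in the work of Cellina \cite{C}.

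\subsection{A Penalized Problem}
Let $\hat{G} := \tilde{G} + \dist(\cdot,K)^2$. It is admissible, it grows quadratically, and it agrees with $\tilde{G}$ to first order on $K$. For $\tau \in [0,\theta]$ let $\beta(s) = \Lambda(s^2+\tau^2)^{1/2}$, and let $w \in H^1(\T)$ be a minimizer of
$$\int_\T \hat{G}(\nabla w) + \beta(w-\phi)\,dx.$$
Then $L_{\hat{G}}w = f$, where $f \in \partial\beta(w-\phi)$ almost everywhere. In particular $|f| \leq \Lambda$.

We first show that $\nabla w \in K$. For $h \in \R^3$ let $\kappa = \max_{p\in K}p\cdot h$. We have $\kappa \geq 0$, because $0 = \int_\T\nabla\phi \in K$. Let $w^h = w(\cdot+h) - \kappa$. Since $\phi(\cdot+h) - \kappa \leq \phi$, on the set $\{w^h > w\}$ we have $(w-\phi)(\cdot+h) > w-\phi$, and hence $f(\cdot+h) \geq f$. Testing the two equations with $(w^h-w)_+$ gives
$$\int_{\{w^h>w\}}\big(\nabla\hat{G}(\nabla w^h) - \nabla\hat{G}(\nabla w)\big)\cdot(\nabla w^h - \nabla w)\,dx \leq 0.$$
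By strict convexity, $(w^h-w)_+$ is constant. The constant is zero, because $w^h - w$ has mean $-\kappa \leq 0$. Since $h$ is arbitrary, $w$ is Lipschitz and $\nabla w \in K$. Thus $L_{\tilde{G}}w = f$.

Next we compare the energies of $w$ and $u$. Since $\Lambda|s| \leq \beta(s) \leq \Lambda|s| + \theta$, minimality gives
$$\int_\T G(\nabla w) - G(\nabla u) + \Lambda|w-u|\,dx \leq 5\theta.$$
Let $\mu > 0$ satisfy $D^2G \geq 2\mu I$ on $K$. Expanding $G$ around $\nabla u$ and integrating by parts, we obtain
$$\mu\|\nabla w - \nabla u\|_{L^2}^2 + (\Lambda - \|L_Gu\|_{L^\infty})\|w-u\|_{L^1} \leq 5\theta.$$
As $|\nabla(w-u)| \leq \operatorname{diam}K$, it follows that
\begin{equation}\label{Converge}
\|w-u\|_{L^\infty} + \|\nabla w - \nabla u\|_{L^2} \to 0 \quad \text{as } \theta \to 0,
\end{equation}
uniformly in $\tilde{G}$, $\phi$ and $\tau$. This proves (i).

If $\tau > 0$, $\tilde{G}$ is regular and $\phi$ is smooth, then $w$ is a Lipschitz solution of $L_{\tilde{G}}w = \beta'(w-\phi)$. It is therefore smooth, by the De Giorgi-Nash theorem and the Schauder estimates (see \cite{GT}). This proves the last assertion of the lemma.

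\subsection{Barriers}
For (ii) and (iii) we take $\tau = 0$, so that $f = \Lambda$ where $w > \phi$ and $f = -\Lambda$ where $w < \phi$. Suppose that $W$ is Lipschitz in a ball $B$, and that
$$W \geq \phi \text{ and } L_{\hat{G}}W \leq \Lambda \text{ in } B, \qquad W \geq w \text{ on } \partial B.$$
On $\{w > W\}$ we have $f = \Lambda$, so testing with $(w-W)_+$ shows that $w \leq W$ in $B$. The analogous statement holds for lower barriers. Taking $W = \phi$ in both gives (iii).

For (ii), assume that $x_0 = 0$ and that $\phi$ is affine in $B_d$, with gradient $q \in K$. Let
$$g(v) := \hat{G}(q+v) - \hat{G}(q) - \nabla\hat{G}(q)\cdot v \geq 0.$$
For $|v| \leq 1$ we have $g(v) \leq g(v) + g(-v) \leq C|v|^2 + 4\theta$, where $C \geq 1$ depends only on $G$ and $K$. Hence the Legendre transform $g^*$ is nonnegative, vanishes at the origin, and satisfies
$$g^*(y) \geq \frac{|y|^2}{4C} - 4\theta \quad \text{for } |y| \leq 1.$$
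With $\lambda = \Lambda/3$, let $W^\pm := \phi \pm \lambda^{-1}g^*(\pm\lambda x)$ in $B_d$. Then $\nabla\hat{G}(\nabla W^\pm) = \nabla\hat{G}(q) \pm \lambda x$, so $L_{\hat{G}}W^\pm = \pm\Lambda$. Moreover $W^- \leq \phi \leq W^+$, and on $\partial B_d$ we have
$$|W^\pm - \phi| \geq \frac{\lambda d^2}{4C} - \frac{4\theta}{\lambda}.$$
By (\ref{Converge}), the right side exceeds $\|w-\phi\|_{L^\infty}$ when $\theta$ is small. We conclude that $W^- \leq w \leq W^+$ in $B_d$, and in particular that $w(0) = \phi(0)$. \qed

\end{document}
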